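\documentclass[11pt, reqno]{amsart}
\usepackage{amssymb, amsmath, amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{enumitem}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{setup}[theorem]{Setup}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbf A}
\newcommand{\calO}{\mathcal O}
\newcommand{\calX}{\mathcal X}
\newcommand{\ee}{\mathbf e}
\newcommand{\defi}[1]{\textsf{#1}}
\DeclareMathOperator{\HH}{H}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
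\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\fil}{fil}
\DeclareMathOperator{\rsw}{rsw}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\val}{val}

\title[Large primes and the Hasse principle on K3 surfaces]{Large primes and the Hasse principle on polarized K3~surfaces with potentially good reduction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Brauer classes of order $2$ or $3$ can obstruct the Hasse principle on a K3 surface, and $p$-primary classes can obstruct weak approximation for arbitrarily large primes $p$. We prove that on a polarized K3 surface with potentially good reduction everywhere, the Brauer--Manin obstruction to the Hasse principle involves only primes $p\le 61$. The bound is independent of the degree, the Picard lattice, and the number field. The main step is to determine the joint values of all wild Brauer classes on a $p$-adic disc.
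\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main results}
Let $X$ be a K3 surface over a number field $k$. Every subgroup $B\subset\Br(X)$ defines a set $X(\A_k)^B$ of adelic points containing $X(k)$. It obstructs the Hasse principle if $X(\A_k)\neq\emptyset$ and $X(\A_k)^B=\emptyset$. The orders of the classes that take part in obstructions have been studied from several directions:
\begin{enumerate}[leftmargin=*]
\item Order two: transcendental classes of order $2$ can obstruct the Hasse principle \cite{HVA}.
\item Order three: so can algebraic classes \cite{CN,GLN} and transcendental classes \cite{BVA}.
\item Special families: classes of odd order never do so on Kummer surfaces \cite{SZ,CV}, or on diagonal quartic surfaces over $\Q$ \cite{IS}.
\item Weak approximation: for every $X$ there are infinitely many primes $p$ such that a $p$-primary class obstructs weak approximation over a finite extension of $k$. This follows from \cite[Theorem~C]{BN} and \cite{BZ}.
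\end{enumerate}
This raises the question of whether large primes matter at all for the Hasse principle.

\begin{question}\label{q:main}
Is there an integer $N$ such that, for every K3 surface $X$ over every number field $k$, the set $X(\A_k)^{\Br(X)}$ is nonempty whenever $X(\A_k)^{\Br(X)[N^\infty]}$ is nonempty?
\end{question}

We give a positive answer for surfaces that do not degenerate at any finite place.

\begin{defn}\label{def:pgood}
A K3 surface $X$ over a finite extension $F$ of $\Q_\ell$ has \defi{potentially good polarized reduction} if there are an ample line bundle $L$ on $X$, a finite extension $F'/F$, and a smooth projective model of $X_{F'}$ over $\calO_{F'}$ to which $L$ extends as an ample line bundle.
\end{defn}

\begin{theorem}[see Theorem~\ref{thm:global}]\label{thm:intro}
Let $N$ be the product of the primes $p\le 61$. Let $X$ be a K3 surface over a number field $k$, with potentially good polarized reduction at every finite place. Then
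\[
X(\A_k)^{\Br(X)[N^\infty]}\neq\emptyset\quad\Longrightarrow\quad X(\A_k)^{\Br(X)}\neq\emptyset .
\]
Moreover, the group of all classes of order prime to $N$ does not obstruct the Hasse principle on $X$.
\end{theorem}

The hypothesis holds for every point of a moduli stack of polarized K3 surfaces with values in the ring of all algebraic integers. It is preserved by field extensions and by twists of the polarized surface. Such surfaces are plentiful. For instance, Rumely's theorem \cite{Rumely} shows that the quartics whose coefficients are algebraic integers and whose discriminant is a unit are Zariski dense among all quartics. We do not answer Question~\ref{q:main} for arbitrary reduction. What remains is described in \S\ref{sec:contact}.

\subsection*{The local theorem}
A $p$-primary class can vary on the points of a surface with good reduction at a place above $p$. We show that there is no constraint on how such classes vary together. In the simplest case the statement is as follows. Two zero-cycles are \defi{Brauer equivalent} if they pair in the same way with every Brauer class.

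\begin{theorem}[see Theorem~\ref{thm:local}]\label{thm:intro-local}
Let $F$ be a finite extension of $\Q_p$ with $p\geq 7$. Let $X$ be a K3 surface over $F$ with a smooth projective model over $\calO_F$, and let $x\in X(F)$. Every zero-cycle of degree one on $X$ is Brauer equivalent to an $F$-point with the same reduction as $x$.
\end{theorem}

Theorem~\ref{thm:local} also covers surfaces that acquire good reduction over an extension of ramification index $e<p$. For large $p$ one can take $e$ to be the order of an automorphism of a K3 surface, so that $e\le 66$. This is the source of the bound in Theorem~\ref{thm:intro}.

\subsection{Relation to earlier work}
Creutz and Viray \cite{CV} studied when the $d$-primary torsion of the Brauer group captures the Brauer--Manin obstruction on a variety of degree $d$. The examples of order three show that this fails for K3 surfaces of degree two. The positive results for Kummer surfaces use the underlying abelian surface, and those of Nakahara \cite{Nakahara} use a fibration. Neither structure is present on a general K3 surface.

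Colliot-Th\'el\`ene and Skorobogatov \cite{CTS13} treated classes of order prime to the residue characteristic at places of good reduction. The principle that surjective evaluation at one place rules out an obstruction appears in \cite{Bright} and \cite{IS}.

The closest work is that of Bright and Newton \cite{BN}, who describe the evaluation of a wild class in terms of Kato's refined Swan conductor \cite{Kato89}. They show that the one-form part of the conductor controls the first-order variation, and that the two-form part forces the class to be nonconstant through a second-order effect. Proposition~\ref{prop:differences} is a version of this second-order phenomenon at every pair of depths. We prove it from Kato's reciprocity law and a computation with symbols that goes back to Bloch and Kato \cite[Lemma~4.1]{BK}. Having all depths available lets us apply $p$-adic stationary phase. The resulting estimate controls the whole $p$-primary Brauer group at once, over a base field that may be arbitrarily ramified and over which the surface need not have good reduction.

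\subsection*{Outline}
In \S\ref{sec:prelims} we state the results we use. In \S\ref{sec:models} we construct Galois-equivariant models and find a disc of rational points around any given one. The second differences of a wild class are computed in \S\ref{sec:differences}, and the local theorem is proved in \S\ref{sec:average}. We deduce the main results in \S\ref{sec:main} and discuss their scope in \S\ref{sec:contact}.

\subsection*{Notation}
A local field is a finite extension of some $\Q_\ell$. For an abelian group $B$, we write $B\{p\}$ for its $p$-primary torsion subgroup. We put $\ee(t)=\exp(2\pi i t)$ for $t\in\Q/\Z$. Everywhere else, $\pi$ denotes a uniformizer.

\section{Preliminaries}\label{sec:prelims}

\subsection{Normalized classes}\label{ss:normalized}\

\smallskip
\noindent Reference: \cite{CTS21}.
\smallskip

Let $X$ be a K3 surface over a field $k$ of characteristic zero. There is a pairing
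\[
\langle\ ,\ \rangle\colon \Br(X)\times\CH_0(X)\to\Br(k),
\]
compatible with extension of $k$. We call $\alpha\in\Br(X)$ \defi{normalized} if $\langle\alpha,c_2(X)\rangle=0$. The class $c_2(X)$ has degree $24$. Hence, for $p\geq 5$, every class in $\Br(X)\{p\}$ is the sum of a normalized $p$-primary class and a class from $\Br(k)$.

If $k$ is a local field, the map $x\mapsto\inv_k\alpha(x)$ is locally constant on $X(k)$.

\subsection{K3 surfaces in positive characteristic}\

\smallskip
\noindent References: \cite[Chapters~9 and~15]{Huybrechts}, \cite{Keum}.
\smallskip

The special fiber of a smooth projective model of a K3 surface is a K3 surface. A K3 surface $Y$ over any field is geometrically simply connected. It satisfies $\HH^0(Y,\Omega^1_Y)=\HH^0(Y,T_Y)=0$, by a theorem of Rudakov and Shafarevich. The space $\HH^0(Y,\Omega^2_Y)$ is spanned by a nowhere vanishing form.

\begin{theorem}[{\cite{Keum}}]\label{thm:keum}
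Let $Y$ be a K3 surface over an algebraically closed field of characteristic $\ell>0$.
\begin{enumerate}[leftmargin=*]
\item The automorphism group of $Y$ acts faithfully on $\HH^2(Y,\Q_{\ell'})$ for $\ell'\neq\ell$.
\item If $\ell\geq5$, an automorphism of finite order has order at most $66$.
\end{enumerate}
\end{theorem}

By the Lefschetz formula, every automorphism has an integer trace on the $22$-dimensional space in (1). Thus the characteristic polynomial of an automorphism of prime order $p$ has rational coefficients and is divisible by the $p$-th cyclotomic polynomial. It follows that $p\le 23$.

\subsection{Swan conductors}\label{ss:swan}\

\smallskip
\noindent References: \cite[\S\S2, 5--7]{Kato89}, \cite[\S\S2--3 and Theorem~B]{BN}.
\smallskip

Fix a prime $p$. For a $\Q$-algebra $A$ put $\HH^r(A)=\HH^r_{\text{\'et}}(A,\Q_p/\Z_p(r-1))$. If $A$ is a field, then $\HH^2(A)=\Br(A)\{p\}$. We write $\{\chi,f_1,\dots,f_s\}\in\HH^{r+s}(A)$ for the cup product of $\chi\in\HH^r(A)$ with the Kummer classes of units $f_1,\dots,f_s$.

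Let $M$ be a henselian discretely valued field of characteristic $0$, with residue field $\kappa$ of characteristic $p$. Kato defines homomorphisms
\[
\lambda\colon\Omega^r_\kappa\to\HH^{r+1}(M),\qquad
\lambda\Bigl(h\,\frac{d\bar f_1}{\bar f_1}\wedge\dots\wedge\frac{d\bar f_r}{\bar f_r}\Bigr)=\{\chi_h,f_1,\dots,f_r\}.
\]
Here $f_i\in\calO_M^\times$, and $\chi_h$ is the unramified character given by the equation $z^p-z=h$. There is a compatible construction over the henselization of $\calO_M[T]$ along the maximal ideal of $\calO_M$.

Now let $E$ be a local field with uniformizer $\pi$ and residue field $\F$. Let $\calX$ be a smooth $\calO_E$-scheme with geometrically integral fibers $X_E$ and $Y$. Let $K$ be the henselization of the function field of $X_E$ at the generic point of $Y$. The following statement collects results of Kato and of Bright and Newton. Part (1) also uses purity for the Brauer group \cite[\S3.7]{CTS21}.

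\begin{theorem}\label{thm:kato}
There is an increasing exhaustive filtration $(\fil_n)_{n\geq0}$ of $\Br(X_E)$ by subgroups, with the following properties.
\begin{enumerate}[leftmargin=*]
\item The group $\fil_0$ contains every class of order prime to the characteristic of $\F$. There is a residue map $\fil_0\to\HH^1(Y,\Q/\Z)$ with kernel $\Br(\calX)$, which extends the isomorphism $\Br(E)\simeq\HH^1(\F,\Q/\Z)$.
\item For $n\geq1$ there is a homomorphism
\[
\rsw_n\colon\fil_n\to\HH^0(Y,\Omega^2_Y)\oplus\HH^0(Y,\Omega^1_Y)
\]
with kernel $\fil_{n-1}$. If $\rsw_n(\alpha)=(\omega,\beta)$, then $d\beta=\pm n\omega$.
\item Suppose that $\F$ has characteristic $p$ and that $\alpha\in\fil_n$ is $p$-primary. The pair $\rsw_n(\alpha)=(\omega,\beta)$ is characterized by the identity
\begin{equation}\label{eq:rsw}
\{\alpha,1+\pi^nT\}=\lambda(T\omega)+\{\lambda(T\beta),\pi\}
\end{equation}
in $\HH^3(\calO_K[T]^h[1/p])$, where the henselization is taken along $\pi$.
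\end{enumerate}
\end{theorem}

The identity \eqref{eq:rsw} is functorial. In particular, if $M$ is a henselian discretely valued extension of $K$ with uniformizer $\pi$, we may substitute any element of $\calO_M$ for $T$.

The \defi{conductor} of $\alpha$ is the least $n$ with $\alpha\in\fil_n$. We call $\alpha$ \defi{tame} if its conductor is $0$, and \defi{wild} otherwise.

\begin{cor}\label{cor:k3}
Suppose that $\calX$ is a smooth projective model of a K3 surface.
\begin{enumerate}[leftmargin=*]
\item A tame class pairs to zero with every zero-cycle of degree $0$ on $X_E$.
\item If $\alpha$ has conductor $n\geq1$, then $\rsw_n(\alpha)=(\omega,0)$ with $\omega$ nowhere vanishing, and $n$ is divisible by the characteristic of $\F$.
\item For $n\geq1$, the group $\fil_n/\fil_{n-1}$ has at most $\#\F$ elements.
\end{enumerate}
\end{cor}

\begin{proof}
We have $\HH^1(Y,\Q/\Z)=\HH^1(\F,\Q/\Z)$, so $\fil_0=\Br(E)+\Br(\calX)$. A closed point of $X_E$ with residue field $E'$ extends to an $\calO_{E'}$-point of $\calX$, and $\Br(\calO_{E'})=0$. This gives (1). Parts (2) and (3) follow from Theorem~\ref{thm:kato}(2), because $\beta=0$ and hence $n\omega=0$.
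\end{proof}

\section{Equivariant models and discs of rational points}\label{sec:models}

\begin{setup}\label{setup:model}
Let $X$ be a K3 surface over a local field $F$ with residue field $\F$. An \defi{equivariant model of degree $e$} consists of:
\begin{enumerate}[leftmargin=*]
\item a finite Galois extension $F'/F$ with group $\Gamma=I\rtimes\Delta$, where $I$ is the inertia group and $\#I=e$;
\item a smooth projective model $\calX'$ of $X_{F'}$ over $\calO_{F'}$ to which the semilinear action of $\Gamma$ extends.
\end{enumerate}
Put $E=(F')^\Delta$. Then $E/F$ is totally ramified of degree $e$, and $F'/E$ is unramified. By \'etale descent, $\calX=\calX'/\Delta$ is a smooth projective model of $X_E$. The conductor of $\alpha\in\Br(X)$ means the conductor of $\alpha_E$ with respect to $\calX$. The words tame and wild are used in the same way.
\end{setup}

\begin{prop}\label{prop:model}
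Suppose that $X$ has potentially good polarized reduction. Then $X$ has an equivariant model whose degree $e$ has no prime factor larger than $23$. If the characteristic of $\F$ is larger than $23$, we may also require that $e\le66$.
\end{prop}

\begin{proof}
Take $L$, $F'$ and a model $\calX'$ as in Definition~\ref{def:pgood}, with $F'/F$ Galois with group $\Gamma$. The special fiber $Y'$ is not ruled, and $L$ is defined over $F$. By the theorem of Matsusaka and Mumford \cite[Theorem~2]{MM}, the action of $\Gamma$ on $X_{F'}$ extends to $\calX'$.

Let $I_0$ be the kernel of the action of the inertia group $I$ on $Y'$. It is normal in $\Gamma$. We claim that $\calX'/I_0$ is smooth over $\calO''=\calO_{F'}^{I_0}$, with special fiber $Y'$.

Since $\HH^0(Y',T_{Y'})=0$, deformations of $Y'$ have no nontrivial automorphisms that restrict to the identity on $Y'$. The deformation functor is therefore pro-represented by a complete local algebra $A$ over the Witt vectors. Let $\rho\colon A\to\calO_{F'}$ classify the formal completion of $\calX'$. For $\gamma\in I_0$, the maps $\gamma\rho$ and $\rho$ classify isomorphic deformations, so they are equal. Thus $\rho$ takes values in $\calO''$, and the completion of $\calX'$ is the base change of a smooth formal scheme $\mathfrak X''$ over $\calO''$. This identification is $I_0$-equivariant, again because there are no nontrivial automorphisms restricting to the identity on $Y'$. Taking invariants commutes with completion, so the completion of $\calX'/I_0$ is $\mathfrak X''$. This proves the claim.

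After replacing $F'$ by $(F')^{I_0}$, we may assume that $I$ acts faithfully on $Y'$. Enlarging $F'$ by an unramified extension whose degree is divisible by $\#\Gamma$, we arrange that a lift of Frobenius generates a complement $\Delta$ to $I$. The prime factors of $\#I$ are at most $23$, by the remark after Theorem~\ref{thm:keum}. If the residue characteristic exceeds $23$, then $I$ is tame and hence cyclic. In that case $\#I\le66$ by Theorem~\ref{thm:keum}(2).
\end{proof}

\begin{lemma}\label{lem:tame}
In Setup~\ref{setup:model}, let $p\geq5$ be a prime not dividing $e$. Every normalized tame class $\alpha\in\Br(X)\{p\}$ vanishes at every point of $X(F)$.
\end{lemma}

\begin{proof}
For $x\in X(F)$, the cycle $z=24x-c_2(X)$ has degree $0$. By Corollary~\ref{cor:k3}(1),
\[
24e\cdot\inv_F\alpha(x)=e\cdot\inv_F\langle\alpha,z\rangle=\inv_E\langle\alpha_E,z_E\rangle=0.
\]
Since $p\nmid24e$, we obtain $\alpha(x)=0$.
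\end{proof}

\begin{setup}\label{setup:disc}
In Setup~\ref{setup:model}, suppose that $\F$ has characteristic $p$ and cardinality $q$, and that $p\nmid e$. Fix a point $x\in X(F)$. Since $E/F$ is totally and tamely ramified, we can choose a uniformizer $\pi$ of $E$ with $\pi^e\in F$. We normalize valuations by $\val(\pi)=1$. The formula $\theta(\gamma)=\gamma(\pi)/\pi$ defines an isomorphism $\theta\colon I\to\mu_e$. Let $R$ be the completed local ring of $\calX$ at the reduction of $x$.
\end{setup}

\begin{prop}\label{prop:disc}
In Setup~\ref{setup:disc}, there are coordinates $R=\calO_E[[u,w]]$ centered at $x$ and integers $1\le a\le b\le e$ with the following properties.
\begin{enumerate}[leftmargin=*]
\item The points of $X(E)$ with coordinates in
\[
D=\pi^a\calO_F\times\pi^b\calO_F
\]
are defined over $F$.
\item The conductor $n$ of a wild class in $\Br(X)\{p\}$ satisfies $n\equiv a+b\bmod e$.
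\item Every class in $\Br(X)$ of order prime to $p$ is constant on $D$.
\end{enumerate}
\end{prop}

\begin{proof}
The group $\Gamma$ acts on $R'=R\otimes_{\calO_E}\calO_{F'}$ and preserves the ideal $J$ of the section $x$. Put $F_0=(F')^I$. The ring $\calO_{F_0}$ contains $1/e$ and $\mu_e$, so
\[
J=\bigoplus_{c\in\Z/e}J_c,\qquad J_c=\{f\in J:\gamma f=\theta(\gamma)^cf\text{ for all }\gamma\in I\}.
\]
For $\delta\in\Delta$ we have $\theta(\delta^{-1}\gamma\delta)=\delta^{-1}(\theta(\gamma))$, so $\Delta$ preserves each $J_c$. By Galois descent along $\calO_{F_0}/\calO_F$, the module $J_c$ is spanned by its $\Delta$-invariants. We can therefore choose $\Delta$-invariant elements $u\in J_a$ and $w\in J_b$ that form a basis of $J$ modulo the maximal ideal. We take $1\le a,b\le e$, and swap $u$ and $w$ if necessary. Then $R=\calO_E[[u,w]]$.

(1) Let $\Gamma$ act on the ring of restricted power series $\calO_{F'}\langle s,t\rangle$ through the coefficients. The homomorphism
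\[
R'\to\calO_{F'}\langle s,t\rangle,\qquad u\mapsto\pi^as,\quad w\mapsto\pi^bt,
\]
is $\Gamma$-equivariant. It thus gives an $F$-morphism $\Spec A[1/p]\to X$, where $A=\calO_F\langle s,t\rangle$. The points of $D$ are the images of the points $(s,t)\in\calO_F^2$.

(2) Write $\rsw_n(\alpha_E)=(\omega,0)$, so that $\{\alpha,1+\pi^nT\}=\lambda(T\omega)$. Extend scalars to $F'$ and apply $\gamma\in I$, which fixes $\alpha$. We get
\[
\{\alpha,1+\theta(\gamma)^n\pi^nT\}=\lambda(T\,\gamma\omega).
\]
Compare this with the result of substituting $\theta(\gamma)^nT$ for $T$ in the first identity. Since \eqref{eq:rsw} characterizes the forms, $\gamma\omega=\theta(\gamma)^n\omega$. At the reduction of $x$, the form $\omega$ is a nonzero multiple of $du\wedge dw$, which $\gamma$ multiplies by $\theta(\gamma)^{a+b}$. As $\theta$ remains injective modulo $\pi$, we conclude that $n\equiv a+b\bmod e$.

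(3) The ring $A$ is regular and $A/\pi^eA=\F[s,t]$. By purity \cite[\S3.7]{CTS21}, a class in $\Br(A[1/p])$ of order $m$ prime to $p$ has a residue in $\HH^1(\F[s,t],\Z/m)=\HH^1(\F,\Z/m)$. It is therefore the sum of a class from $\Br(F)$ and a class from $\Br(A)$. The latter vanishes on $\calO_F$-points.
\end{proof}

\section{Second differences of a wild class}\label{sec:differences}

We keep Setup~\ref{setup:disc} and the coordinates of Proposition~\ref{prop:disc}. Fix a class $\alpha\in\Br(X)\{p\}$ of conductor $n\geq1$. Write
\[
\rsw_n(\alpha_E)=(\omega,0),\qquad \omega=h(u,w)\,du\wedge dw,\qquad h\in\F[[u,w]].
\]
By Corollary~\ref{cor:k3}(2), the constant $c=h(0,0)$ is nonzero. For $u_0,w_0\in\pi\calO_E$, let $\varphi(u_0,w_0)\in\Q_p/\Z_p$ be the invariant of $\alpha_E$ at the $E$-point with these coordinates.

\begin{prop}\label{prop:differences}
Let $u_0,w_0\in\pi\calO_E$, and let $\epsilon,\delta,\delta'\in\pi\calO_E$.
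\begin{enumerate}[leftmargin=*]
\item If $\val(\delta)+\val(\delta')\geq n$, then
\[
\varphi(u_0,w_0+\delta+\delta')-\varphi(u_0,w_0+\delta)-\varphi(u_0,w_0+\delta')+\varphi(u_0,w_0)=0.
\]
\item If $\val(\epsilon)+\val(\delta)=n$, and $\tau\in\F$ is the reduction of $\epsilon\delta/\pi^n$, then
\[
\varphi(u_0+\epsilon,w_0+\delta)-\varphi(u_0+\epsilon,w_0)-\varphi(u_0,w_0+\delta)+\varphi(u_0,w_0)
=\pm\frac{\val(\epsilon)}{p}\Tr_{\F/\F_p}(c\tau).
\]
\end{enumerate}
\end{prop}

To prove the proposition, we express $\varphi$ through a bimultiplicative pairing. For a complete discretely valued field $C$ with uniformizer $\pi$, let $C\{\!\{z\}\!\}$ be the fraction field of the $\pi$-adic completion of $\calO_C[[z]][1/z]$. Put
\[
M_1=E\{\!\{u\}\!\},\qquad M=M_1\{\!\{w\}\!\}.
\]
Both fields have uniformizer $\pi$. Their residue fields are $\F((u))$ and $\kappa=\F((u))((w))$, respectively. The inclusion $R\subset\calO_M$ makes $M$ an extension of the field $K$ of \S\ref{ss:swan}.

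Composing Kato's residue maps \cite[\S1]{Kato86}, first at $\pi$ and then at the remaining variables, gives homomorphisms
\[
\inv_{M_1}\colon\HH^3(M_1)\to\Q_p/\Z_p,\qquad \inv_M\colon\HH^4(M)\to\Q_p/\Z_p.
\]
For $r\in\F$ we have
\begin{equation}\label{eq:inv}
\inv_M\{\chi_r,u,w,\pi\}=\pm\tfrac1p\Tr_{\F/\F_p}(r).
\end{equation}
All signs in this section depend only on conventions.

\begin{lemma}\label{lem:reciprocity}
For $u_0,w_0\in\pi\calO_E$, we have $\varphi(u_0,w_0)=\pm\inv_M\{\alpha,u-u_0,w-w_0\}$.
\end{lemma}

\begin{proof}
We use Kato's reciprocity law \cite[Proposition~1.7]{Kato86} for the two-dimensional complete regular local rings $\calO_{M_1}[[w]]$ and $\calO_E[[u]]$. It applies to classes in $\HH^4$, respectively $\HH^3$, of the fraction field. It says that if we take the residue at each prime of height one, followed by the residue at the closed point, the results sum to zero.

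The element $u-u_0$ is a unit of $\calO_{M_1}$, and $\alpha$ is defined over $\calO_{M_1}[[w]][1/p]$. Hence $\{\alpha,u-u_0,w-w_0\}$ has residues only at the primes $(\pi)$ and $(w-w_0)$. The reciprocity law gives
\[
\inv_M\{\alpha,u-u_0,w-w_0\}=\pm\inv_{M_1}\{\alpha|_{w=w_0},u-u_0\}.
\]
The class $\alpha|_{w=w_0}$ is defined over $\calO_E[[u]][1/p]$. So the class on the right has residues only at $(\pi)$ and $(u-u_0)$. A second application shows that its invariant is $\pm\varphi(u_0,w_0)$.
\end{proof}

Define $[f,g]=\pm\inv_M\{\alpha,f,g\}$ for $f,g\in M^\times$, with the sign chosen so that
\begin{equation}\label{eq:bilinear}
\varphi(u_0,w_0)=[u-u_0,\,w-w_0].
\end{equation}
This pairing is bimultiplicative and antisymmetric, and it satisfies the Steinberg relation.

\begin{lemma}\label{lem:top}
For $t\in\calO_M$ and $g\in M^\times$, we have
\[
[1+\pi^nt,\,g]=\pm\val(g)\cdot\inv_M\{\lambda(\bar t\omega),\pi\}.
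\]
\end{lemma}

\begin{proof}
Substituting $t$ for $T$ in \eqref{eq:rsw} gives $\{\alpha,1+\pi^nt\}=\lambda(\bar t\omega)$. If $g$ is a unit, then
\[
\{\lambda(\bar t\omega),g\}=\lambda(\bar t\omega\wedge d\bar g/\bar g)=0,
\]
because $[\kappa:\kappa^p]=p^2$ and so $\Omega^3_\kappa=0$. The general case follows by writing $g$ as a unit times a power of $\pi$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:differences}]
Put $U=u-u_0$ and $W=w-w_0$. These are units of $\calO_M$, with reductions $u$ and $w$.

(1) By \eqref{eq:bilinear}, the expression equals $[U,g]$, where
\[
g=\frac{W(W-\delta-\delta')}{(W-\delta)(W-\delta')}=1-\frac{\delta\delta'}{(W-\delta)(W-\delta')}\in1+\pi^n\calO_M.
\]
It vanishes by Lemma~\ref{lem:top}, since $U$ is a unit.

(2) By \eqref{eq:bilinear}, the expression equals $[1-y,1-z]$, where $y=\epsilon/U$ and $z=\delta/W$. Put $g=1+yz/(1-y)$, so that $(1-y)g=1-y(1-z)$. The Steinberg relation gives
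\[
0=[(1-y)g,\ y(1-z)]=[1-y,1-z]+[g,\ y(1-z)].
\]
We have $g=1+\pi^nt$ with $\bar t=\tau/(uw)$, and $\val(y(1-z))=\val(\epsilon)$. Moreover,
\[
\lambda(\bar t\omega)=\lambda\Bigl(\tau h\,\frac{du}{u}\wedge\frac{dw}{w}\Bigr)=\{\chi_{\tau h},u,w\}=\{\chi_{c\tau},u,w\}.
\]
The last equality holds because, by Hensel's lemma, every element of the maximal ideal of $\F[[u,w]]$ has the form $f^p-f$. Now apply Lemma~\ref{lem:top} and \eqref{eq:inv}.
\end{proof}

\section{Averaging over a disc}\label{sec:average}

\begin{theorem}\label{thm:local}
In Setup~\ref{setup:disc}, suppose that $p\geq7$ and $p>e$. Let $\xi\colon\Br(X)\{p\}\to\Q/\Z$ be a homomorphism such that $\xi(\alpha)=\inv_F\alpha(x)$ for every tame $\alpha$. Then there is a point $y\in D\subset X(F)$ such that
\[
\inv_F\alpha(y)=\xi(\alpha)\qquad\text{for all }\alpha\in\Br(X)\{p\}.
\]
\end{theorem}

We assume $p\geq 7$ and $p>e$ throughout this section. Give $D$ its Haar measure of total mass one. For $\alpha\in\Br(X)\{p\}$ and $y\in D$ put
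\[
\varphi_\alpha(y)=\inv_E\alpha_E(y)=e\cdot\inv_F\alpha(y).
\]
For an integer $n\geq1$ put
\[
S_n=\{\,i\in\Z:\ 1\le i\le n/2,\ \ i\equiv a\bmod e,\ \ p\nmid i\,\}.
\]

\begin{lemma}\label{lem:phase}
If $\alpha$ has conductor $n\geq1$, then $\bigl|\int_D\ee(\varphi_\alpha)\bigr|\le q^{-\#S_n}$.
\end{lemma}

\begin{proof}
Let $\Lambda=\{\delta\in\pi^b\calO_F:\val(\delta)\geq n/2\}$. For $(u_0,w_0)\in D$, Proposition~\ref{prop:differences}(1) shows that
\[
\delta\mapsto\varphi_\alpha(u_0,w_0+\delta)-\varphi_\alpha(u_0,w_0)
\]
is a homomorphism on $\Lambda$. So the integral of $\ee(\varphi_\alpha)$ over a coset of $\{0\}\times\Lambda$ vanishes unless $\varphi_\alpha$ is constant on that coset. Let $Z\subset D$ be the union of the cosets on which it is constant. It is enough to show that, for each $w_0$, the slice $Z_{w_0}=\{u_0:(u_0,w_0)\in Z\}$ has measure at most $q^{-\#S_n}$ in $\pi^a\calO_F$.

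Suppose that $u_0$ and $u_0+\epsilon$ lie in $Z_{w_0}$ and that $i=\val(\epsilon)\in S_n$. Put $j=n-i\geq n/2$. By Proposition~\ref{prop:disc}(2) we have $j\equiv b\bmod e$. Since $j\geq1$ and $b\le e$, it follows that $\pi^j\calO_F\subset\Lambda$. We can thus choose $\delta\in\Lambda$ of valuation $j$ for which the trace in Proposition~\ref{prop:differences}(2) is nonzero. As $p\nmid i$, the right side of that formula is nonzero. The left side is zero by the definition of $Z$, a contradiction.

Write elements of $\pi^a\calO_F$ as series $\sum r_i\pi^i$, where $i=a,a+e,a+2e,\dots$ and the $r_i$ are Teichm\"uller representatives of $\F$. We have shown that, for elements of $Z_{w_0}$ and $i\in S_n$, the digit $r_i$ is determined by the preceding digits. This gives the required bound.
\end{proof}

By Corollary~\ref{cor:k3}(2) and Proposition~\ref{prop:disc}(2), the conductor of a wild class in $\Br(X)\{p\}$ is a positive solution of
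\[
n\equiv0\bmod p,\qquad n\equiv a+b\bmod e.
\]
List these solutions as $n_r=n_1+(r-1)pe$, for $r\geq1$.

\begin{lemma}\label{lem:count}
We have $\#S_{n_r}\geq2r-1$.
\end{lemma}

\begin{proof}
We have $n_1\geq p>e\geq a+b-e$ and $n_1\equiv a+b\bmod e$. Hence $n_1\geq a+b\geq2a$. It follows that $a+te\le n_r/2$ for all $0\le t\le(r-1)(p-1)/2$.

The integer $a$ is not divisible by $p$, since $1\le a\le e<p$. Among the remaining values of $t$, at most $r-1$ make $a+te$ divisible by $p$. Therefore
\[
\#S_{n_r}\geq1+(r-1)\frac{p-1}{2}-(r-1)\geq1+2(r-1),
\]
where the last step uses $p\geq7$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
Each class imposes a closed condition on $y$, and $D$ is compact. It therefore suffices to treat the classes in a finite subgroup $B\subset\Br(X)\{p\}$.

Let $B_0\subset B$ be the subgroup of tame classes, and put $\bar B=B/B_0$. For $\alpha\in B_0$, Corollary~\ref{cor:k3}(1) shows that $\varphi_\alpha$ is the constant $e\,\xi(\alpha)$. So the function $\varphi_\alpha-e\,\xi(\alpha)$ depends only on the image of $\alpha\in B$ in $\bar B$. Since $p\nmid e$, the points we seek are the common zeros of these functions. By orthogonality of characters, they form a set of measure
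\begin{equation}\label{eq:fourier}
\frac1{\#\bar B}\sum_{\alpha\in\bar B}\int_D\ee\bigl(\varphi_\alpha-e\,\xi(\alpha)\bigr).
\end{equation}

The zero class contributes $1$ to the sum. By Corollary~\ref{cor:k3}(3), at most $q^{r-1}$ elements of $\bar B$ have conductor less than $n_r$, and at most $(q-1)q^{r-1}$ have conductor equal to $n_r$. Choose $s\geq 1$ so that all conductors in $B$ are at most $n_s$. By Lemmas~\ref{lem:phase} and~\ref{lem:count}, the total contribution of the nonzero classes has absolute value at most
\[
\sum_{r=1}^s(q-1)q^{r-1}\cdot q^{-(2r-1)}=(q-1)\sum_{r=1}^sq^{-r}=1-q^{-s}<1.
\]
Hence the measure \eqref{eq:fourier} is positive.
\end{proof}

\section{Proof of the main results}\label{sec:main}

\begin{proof}[Proof of Theorem~\ref{thm:intro-local}]
The given model is an equivariant model of degree $1$, with $F'=F$. Let $z$ be a zero-cycle of degree one, and put $\xi(\alpha)=\inv_F\langle\alpha,z\rangle$. By Corollary~\ref{cor:k3}(1), $\xi$ agrees on tame classes with evaluation at any $F$-point. Theorem~\ref{thm:local} gives a point $y\in D$ that pairs with $\Br(X)\{p\}$ as $z$ does. Classes of order prime to $p$ are tame, so $y$ and $z$ are Brauer equivalent.
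\end{proof}

For a set of primes $\Sigma$, write $\Br(X)=\Br(X)_\Sigma\oplus\Br(X)_{\Sigma'}$. Here the first summand is $\bigoplus_{p\in\Sigma}\Br(X)\{p\}$, and the second is the sum over the remaining primes.

\begin{theorem}\label{thm:global}
Let $X$ be a K3 surface over a number field $k$. Suppose that $X_{k_v}$ has an equivariant model of degree $e_v$ for every finite place $v$. Let $\Sigma$ be a set of primes such that every $p\notin\Sigma$ satisfies:
\begin{enumerate}[leftmargin=*]
\item $p\geq7$;
\item $p\nmid e_v$ for every finite place $v$;
\item $p>e_v$ for every place $v$ above $p$.
\end{enumerate}
For every $(x_v)\in X(\A_k)$ there is a point $(y_v)\in X(\A_k)^{\Br(X)_{\Sigma'}}$ such that $\alpha(y_v)=\alpha(x_v)$ for all places $v$ and all $\alpha\in\Br(X)_\Sigma$.
\end{theorem}

\begin{proof}
Let $v$ lie above a prime $p\notin\Sigma$. Define a homomorphism
\[
\xi_v\colon\Br(X_{k_v})\{p\}\to\Q_p/\Z_p,\qquad \xi_v(\alpha)=\tfrac1{24}\inv_{k_v}\langle\alpha,c_2(X)\rangle .
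\]
It agrees with evaluation at $x_v$ on constant classes. By Lemma~\ref{lem:tame} it also does so on normalized tame classes, and hence on all tame $p$-primary classes. Theorem~\ref{thm:local} gives a point $y_v$ in the disc around $x_v$ that realizes $\xi_v$. All normalized $p$-primary classes vanish at $y_v$. By Proposition~\ref{prop:disc}(3), classes of order prime to $p$ take the same value at $x_v$ and $y_v$. At all other places put $y_v=x_v$. This proves the assertion about $\Br(X)_\Sigma$.

Now fix $p\notin\Sigma$ and a normalized class $\alpha\in\Br(X)\{p\}$. We check that $\alpha(y_v)=0$ at every place.
\begin{itemize}[leftmargin=*]
\item If $v$ lies above $p$, this holds by construction.
\item If $v$ is any other finite place, then $\alpha$ is tame at $v$, and Lemma~\ref{lem:tame} applies.
\item If $v$ is archimedean, it holds because $p$ is odd.
\end{itemize}
Constant classes are orthogonal to every adelic point, by global reciprocity. By \S\ref{ss:normalized}, the point $(y_v)$ is orthogonal to all of $\Br(X)\{p\}$.
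\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:intro}]
Choose the equivariant models given by Proposition~\ref{prop:model}. Every prime $p\geq67$ then satisfies conditions (1)--(3) of Theorem~\ref{thm:global}. So we may take $\Sigma$ to be the set of primes dividing $N$. If $(x_v)$ is orthogonal to $\Br(X)[N^\infty]$, then $(y_v)$ is orthogonal to all of $\Br(X)$. For an arbitrary adelic point $(x_v)$, the point $(y_v)$ is orthogonal to every class of order prime to $N$.
\end{proof}

\section{Scope of the results}\label{sec:contact}

\subsection{Weak approximation}
Theorem~\ref{thm:intro} cannot be strengthened to an equality of the two Brauer--Manin sets. Its hypothesis is stable under field extension. By \cite[Theorem~C]{BN} and \cite{BZ}, a suitable extension carries a $p$-primary class with $p\geq67$ that is nonconstant at a place of good reduction above $p$. This is why the proof has to move the adelic point. It is also why bounds on the size of the Brauer group cannot give a result that is uniform in the number field.

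\subsection{Other types of reduction}
Let $X$ be any K3 surface over a number field with $X(\A_k)\neq\emptyset$, and let $p\geq67$. At each place of potentially good polarized reduction, the proof of Theorem~\ref{thm:global} produces a point where all normalized $p$-primary classes vanish. Thus $\Br(X)\{p\}$ can obstruct the Hasse principle only if no such point exists at one of the finitely many other finite places.

Our argument does not reach two situations. If $X$ has potentially good reduction but the polarization does not stay ample, the Galois group may act on smooth models only through flops. The coordinates of Proposition~\ref{prop:disc} are then unavailable. If $X$ does not have potentially good reduction, even classes of order prime to the residue characteristic can vary \cite{Bright}. In both cases we leave Question~\ref{q:main} open.

\end{document}
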